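\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defs}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\title{Contact with spheres and concurrent normals of smooth convex hypersurfaces in $\RR^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the largest number of normals to a convex hypersurface in $\RR^n$ which pass through one point, that is the largest number of points at which spheres with a common centre touch the hypersurface. According to the concurrent normals conjecture this number is always at least $2n$. We prove that it is not bounded below by any positive power of $n$: for every $\eps>0$ there are smooth convex bodies, arbitrarily close to a ball, for which no point of $\RR^n$ lies on more than $C_\eps n^\eps$ normals. The proof rests on the construction of symmetric hypersurfaces with arbitrarily many multiple focal sheets, no three of which meet. We also show that in high dimensions the conjecture fails on an open set of smooth bodies.
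\end{abstract}

\noindent
MR Classification: 52A20, 53A07, 57R45, 58K05

\section{Introduction}

Many Euclidean invariants of a hypersurface come from its contact with spheres or circles. Spheres give the focal set, the ridges and the symmetry set \cite{Porteous}. Circles were used by Montaldi \cite{Montaldi}, and by Giblin, Reeve and Uribe-Vargas \cite{GRU}, who follow the vertices of tangent sections across a surface and ask for global results about them. The prototype of such a global result is the four-vertex theorem, together with its companion: inside every plane oval there is a point lying on four normals. Here we ask what becomes of this companion in high dimensions.

\medskip\noindent
\textbf{\small Concurrent normals.}
By a \textit{smooth body} we mean a convex body $K\subset\RR^n$ whose boundary is $C^\infty$ and has positive Gauss curvature. For $\xi\in\RR^n$, the \textit{number of normals through $\xi$} is the number of points of $\partial K$ whose normal line contains $\xi$. These are the critical points on $\partial K$ of the squared distance from $\xi$.
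\medskip

The centre of an ellipsoid with distinct axes lies on $2n$ normals, and no point lies on more. The \textit{concurrent normals conjecture} \cite[Problem A3]{CFG} states that every convex body in $\RR^n$ has an interior point lying on at least $2n$ normals. Heil \cite{Heil79,Heil85} proved it for $n\le3$ and found six concurrent normals for every $n\ge3$. Pardon \cite{Pardon} proved it for $n=4$ when the boundary is $C^{1,1}$. Points on six normals were studied further in \cite{MM,GP}. For centrally symmetric bodies the conjecture follows from Lusternik--Schnirelmann theory, and every convex polytope even has a point on $2n+2$ normals \cite{NPS}. Recent accounts of the problem are \cite{PS,Siersma}.

Our main result is that no power of the dimension is a valid lower bound, even if the point is allowed to lie outside the body.

\begin{theorem}\label{th:main}
For every $\eps>0$ there is a constant $C_\eps$ with the following property. For every $n\ge2$ there are smooth bodies in $\RR^n$, arbitrarily $C^\infty$-close to the unit ball, such that at most $C_\eps n^\eps$ normals pass through any point of $\RR^n$.
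\end{theorem}

In particular the conjecture is false for all large $n$. The bodies in Theorem~\ref{th:main} are not generic. A variant of the last step of the proof gives a weaker bound which survives perturbation.

\begin{theorem}\label{th:open}
For every $\eps>0$ and all sufficiently large $n$ there is a nonempty $C^\infty$-open set of smooth bodies in $\RR^n$ such that at most $\eps n$ normals pass through any point.
\end{theorem}

The idea is as follows. Take a hypersurface invariant under a product of $r$ orthogonal groups. Each factor gives a sheet of the focal set, consisting of centres of spheres which touch the hypersurface along a whole orbit of that factor. When the symmetry is slightly broken, each such orbit gives a copy of the normals problem in dimension about $n/r$. For an ellipsoid all $r$ sheets pass through the centre, and nothing is gained. Two sheets must always meet, but we show that {\em for every $r$ the sheets can be arranged so that no three meet}. Thus multiplying the dimension by $r$ costs only a factor $2$, and an additive constant, in the number of normals.

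Two devices have precedents elsewhere. Pushing a critical point away to infinity, which we do in Lemma~\ref{lem:saddle} along one branch of the tangent section at a hyperbolic point, is a standard device for open manifolds; see \cite{EM}. Flat perturbations of an umbilic, used in \S\ref{s:count}, also appear in the smooth counterexamples to the Carath\'eodory conjecture announced by Alp\"oge, who credits J.-P.~Smith; see \cite{AU}.

In \S\ref{s:contact} we write down the contact function and introduce the symmetric hypersurfaces and their focal sheets. In \S\ref{s:sheets} we remove the triple points of the sheets, and in \S\ref{s:regular} we put the resulting hypersurfaces in general position. In \S\ref{s:count} we break the symmetry, count normals and prove both theorems. Some open questions are collected in \S\ref{s:further}.

\section{Contact function and symmetric hypersurfaces}\label{s:contact}

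\subsection{Computing the contact by the support function}\label{ss:support}

Let $g$ be a smooth function on the unit sphere $S^{n-1}$. Write $\nabla^Sg$ for its gradient on the sphere and $\xi^\top$ for the component of $\xi$ tangent to the sphere at $p$. For small $c>0$ the function $1+cg$ is the support function of a smooth body, which tends to the unit ball as $c\to0$. The boundary point with outward normal $p$ is $(1+cg(p))p+c\nabla^Sg(p)$. Hence its normal passes through $c\xi$ if and only if
\begin{equation}\label{eq:normal}
\nabla^Sg(p)=\xi^\top ,
\end{equation}
that is, $p$ is a critical point of the \textit{contact function} $g(p)-\la\xi,p\ra$. So it is enough to find functions $g$ for which \eqref{eq:normal} has few solutions for every $\xi$. If $g$ is extended off the sphere, \eqref{eq:normal} becomes a system in $(p,\mu)\in\RR^n\times\RR$:
\begin{equation}\label{eq:lagrange}
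\nabla g(p)-2\mu p=\xi,\qquad |p|^2=1 .
\end{equation}
For large $|\xi|$ there are exactly two solutions, both nondegenerate, since division by $|\xi|$ turns \eqref{eq:normal} into a small perturbation of $(\xi/|\xi|)^\top=0$.

\subsection{Multiplicity}

The \textit{multiplicity} of a zero of a smooth map $F:\RR^k\to\RR^k$ is the dimension of the ring of smooth germs at that point modulo the components of $F$. For analytic $F$ we use two standard facts \cite[\S5]{AGV}. The multiplicity is finite if and only if the zero is isolated among the complex zeros. Under a small holomorphic perturbation such a zero splits into complex zeros with the same total multiplicity. For smooth perturbations we have the following well-known substitute.

\begin{lemma}\label{lem:mult}
If $F_i\to F$ in $C^\infty$, and $F_i$ has $L$ distinct zeros which all tend to $0$, then $F$ has multiplicity at least $L$ at $0$.
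\end{lemma}

\begin{proof}
Let $\mathcal P$ be the space of polynomials of degree less than $L$. Kergin interpolation at the $L$ zeros is a linear map $\mathcal K_i:C^\infty\to\mathcal P$ preserving the values at these points. It is given by integrals of derivatives over the simplices which they span \cite{MiMi}, so if $f_i\to f$ then $\mathcal K_if_i$ tends to the Taylor polynomial of $f$ in $\mathcal P$. The polynomials vanishing at the zeros form a subspace of codimension $L$. Along a subsequence these subspaces tend to some $\mathcal J\subset\mathcal P$. Taking $f_i=\la\phi,F_i\ra$ with $\phi$ any smooth map, we see that the Taylor polynomials of the ideal of $F$ lie in $\mathcal J$. So the local algebra maps onto $\mathcal P/\mathcal J$.
\end{proof}

\subsection{Models and their focal sheets}\label{ss:models}

For integers $d,r\ge0$ put
\[
\Delta=\{q=(u,\rho)\in\RR^d\times\RR^r:\ \rho_j\ge0,\ \ |u|^2+\rho_1+\dots+\rho_r=1\}.
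\]

\begin{defs}
A \textit{model of rank $r$} is a smooth function $G(u,\rho)$ whose partial derivatives $G_j=\partial G/\partial\rho_j$ satisfy $G_1<\dots<G_r$ on $\Delta$.
\end{defs}

Only the values of $G$ near $\Delta$ matter. Given any integers $m_1,\dots,m_r\ge1$, a model defines a function
\[
g(p)=G(u,|y_1|^2,\dots,|y_r|^2),\qquad p=(u,y_1,\dots,y_r),\quad y_j\in\RR^{m_j},
\]
on $S^{n-1}$, where $n=d+\sum m_j$. With $\xi=(x,z_1,\dots,z_r)$, the system \eqref{eq:lagrange} reads
\begin{equation}\label{eq:model}
G_u-2\mu u=x,\qquad 2(G_j-\mu)y_j=z_j\quad(1\le j\le r),\qquad |p|^2=1 .
\end{equation}
When all $m_j=1$ we call this the \textit{reduced system}.

A solution is \textit{$j$-resonant} if $\mu=G_j$; this can hold for at most one $j$. In that case $z_j=0$, and rotating $y_j$ gives a sphere of solutions, which collapses to a point when $y_j=0$.

\medskip\noindent
\textbf{\small Focal sheets.}
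Define $E_j:\Delta\to\RR^d\times\RR^r$ by
\begin{equation}\label{eq:E}
E_j(u,\rho)=\Bigl(G_u-2G_ju,\ \bigl(4(G_l-G_j)^2\rho_l\bigr)_{1\le l\le r}\Bigr).
\end{equation}
The \textit{$j$-th focal sheet} is $Z_j=E_j(\Delta)$. The system \eqref{eq:model} has a $j$-resonant solution if and only if $(x,|z_1|^2,\dots,|z_r|^2)\in Z_j$. We call the model \textit{simple} if no three of its sheets have a common point. By compactness, this is an open condition on $G$ in the $C^1$ topology.
\medskip

We shall often enlarge $d$ by splitting coordinates off the blocks, that is by passing to the model
\begin{equation}\label{eq:enlarge}
G(u,\rho_1+|w_1|^2,\dots,\rho_r+|w_r|^2),
\end{equation}
with $(u,w_1,\dots,w_r)$ in place of $u$. This preserves simplicity. Indeed, the $w_l$-component of the new $E_j$ is $2(G_l-G_j)w_l$. Adding its squared length to the $\rho_l$-component, for each $l$, recovers the old $E_j$.

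\begin{rem}\label{rem:two}
Any two sheets meet. Let $G^{j}(u)$ be the value of $G$ when $\rho_j=1-|u|^2$ and the other $\rho$'s vanish. The functions $G^j$ and $G^l$ agree on the boundary of the unit ball, so their difference has an interior critical point $u$. Then $(\nabla G^j(u),0)\in Z_j\cap Z_l$.
\end{rem}

\section{Focal sheets without triple points}\label{s:sheets}

\begin{theorem}\label{th:simple}
There are simple models of every rank.
\end{theorem}

Models of rank at most $2$ are trivially simple. We raise the rank by splitting the first sheet into two nearby sheets, whose intersection we then move off all the others.

\subsection{Removing a hyperbolic point}

\begin{lemma}\label{lem:saddle}
Let $0<\delta<\frac12$ and $0<\eta\le\sqrt\delta$. There is a smooth function $b(t,v)$ on $\RR^2$ such that
\[
(1-\delta)v^2-\delta t^2+b(t,v)
\]
has no critical point, while $|b|\le4\eta$ and $|\nabla b|\le C\sqrt\delta$ on the strip $|t|\le1$. Here $C$ is an absolute constant.
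\end{lemma}

\begin{proof}
Put $X=\sqrt{1-\delta}\,v+\sqrt\delta\,t$ and $Y=\sqrt{1-\delta}\,v-\sqrt\delta\,t$, so that the quadratic form is $XY$. Fix a smooth $\chi:\RR\to[0,1]$, supported in $[-1,1]$, with $\chi(0)=1$, and set
\[
b=-(X+\sqrt\delta)\,Y\chi(Y/\eta).
\]
Then $XY+b=XY(1-\chi)-\sqrt\delta\,Y\chi$. Its $X$-derivative vanishes only where $\chi=1$. There $\chi'=0$, and the $Y$-derivative is $-\sqrt\delta\ne0$. On the part of the support of $b$ within the strip we have $|Y|\le\eta$ and $|X|\le3\sqrt\delta$, which gives the estimates.
\end{proof}

\subsection{Splitting a sheet}

\begin{prop}\label{prop:split}
If there is a simple model of rank $r\ge2$, then there is one of rank $r+1$.
\end{prop}

\begin{proof}
Let $G$ be a simple model of rank $r$.

\smallskip\noindent
\textit{Step 1: cut-off functions.}
Suppose that $E_1(q)=E_k(q)$ for some $k\ge2$. By \eqref{eq:E}, $u=0$ and $\rho_l(2G_l-G_1-G_k)=0$ for all $l$. Since the $G_l$ are distinct, $q$ is one of the vertices $\rho_l=1$, and $2G_l=G_1+G_k$ there. Adding to $G$ a small generic linear function of $\rho$ excludes these finitely many equalities. So we may assume $E_1(q)\ne E_k(q)$ for all $q\in\Delta$ and $k\ge2$.

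For $k\ge2$ consider the compact set
\[
\mathcal C_k=\{(q^0,q^1,q^k)\in\Delta^3:\ E_1(q^0)=E_1(q^1)=E_k(q^k)\}.
\]
In each such triple $q^k$ differs from $q^0$ and $q^1$. By compactness there are finitely many smooth, compactly supported functions $\beta_\nu:\RR^{d+r}\to[0,1]$, each with a label $k(\nu)\ge2$, having the following property.
\begin{quote}
$(*)$ \ For each $(q^0,q^1,q^k)\in\mathcal C_k$ there is $\nu$ with $k(\nu)=k$ such that $\beta_\nu=1$ near $q^0$ and $q^1$, and $\beta_\nu=0$ near $q^k$.
\end{quote}
These functions are now fixed.

\smallskip\noindent
\textit{Step 2: the new model.}
Let $\delta>0$ be small. Choose a smooth function $\theta:\RR\to[0,1]$ with
\[
\theta(w)=0\ \text{ for }w\le\delta+\tfrac13\delta^2,\qquad
\theta(w)=1\ \text{ for }w\ge\delta+\tfrac23\delta^2 .
\]
Then take $b$ from Lemma~\ref{lem:saddle}, with $\eta$ so small that $|\theta'(w)\,b(t,v)|<\frac14\delta^2$ for $|t|\le1$. For $t\in\RR$ and $V=(v,w)\in\RR^2$ put
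\[
f(t,V)=-2\delta w+\theta(w)\,b(t,v).
\]
On the unit ball, $f$ and $\nabla f$ are $O(\sqrt\delta)$. Finally choose a smooth function $\varphi$ on $[0,\infty)$ with $0\le\varphi'\le1$, such that $\varphi(s)=s$ for $s\le\sqrt\delta$ and $\varphi'(s)=0$ for $s\ge2\sqrt\delta$.

The new model has blocks $\rho_0,\rho_1,\dots,\rho_r$. In place of $u$ it has the variables $u$ and $(t_\nu,V_\nu)\in\RR^3$, one triple for each $\nu$. Let $\Delta'$ be the corresponding set. It projects to $\Delta$ by
\[
q=\Bigl(u,\ \ \rho_0+\rho_1+\sum_\nu t_\nu^2,\ \ \bigl(\rho_k+\sum_{k(\nu)=k}|V_\nu|^2\bigr)_{k\ge2}\Bigr).
\]
Write ${\bf e}_l\in\RR^{d+r}$ for the unit vector along the old coordinate $\rho_l$. Since $\varphi=O(\sqrt\delta)$, the contraction principle shows that the equation
\begin{equation}\label{eq:qtilde}
\tilde q=q+\sum_\nu\beta_\nu(\tilde q)\,\varphi(|V_\nu|^2)\,({\bf e}_1-{\bf e}_{k(\nu)})
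\end{equation}
has a unique solution $\tilde q$, smooth in all the variables. Define
\begin{equation}\label{eq:Gprime}
G'=G(\tilde q)+\delta\rho_1+\sum_\nu\beta_\nu(\tilde q)\bigl(\varphi(|V_\nu|^2)+f(t_\nu,V_\nu)\bigr).
\end{equation}
The gradient of $\varphi(|V|^2)$ is $O(\delta^{1/4})$. Therefore, as $\delta\to0$, we have $\tilde q\to q$ and $G'\to G(q)$, together with their first derivatives, uniformly on $\Delta'$. Moreover $G'_1-G'_0=\delta$. So $G'$ is a model of rank $r+1$ for small $\delta$.

\smallskip\noindent
\textit{Step 3: the possible triple points.}
Suppose that for a sequence $\delta\to0$ three sheets of $G'$ have a common point. Passing to a subsequence, we may assume that their three labels are fixed and that three preimages in $\Delta'$ of the common point converge. Project the three limits to $\Delta$. As for \eqref{eq:enlarge}, the projections have a common image under the corresponding maps $E_j$ of $G$, where the new labels $0$ and $1$ both correspond to the old label $1$.

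Since $G$ is simple, the labels must be $0,1,k$ with $k\ge2$, and the projections form a triple in $\mathcal C_k$. Take $\nu$ as in $(*)$, and drop the index $\nu$ from $t$ and $V$. For small $\delta$, the function $\beta_\nu$ is identically $1$ near the values of $\tilde q$ at the first two preimages, and identically $0$ near its value at the third. Let $x_t$ and $x_V$ be the $t$- and $V$-components of the common point.

\smallskip\noindent
\textit{Step 4: the contradiction.}
Near the preimage with label $k$, the function $G'$ depends on $\rho_k$ and $V$ only through $\rho_k+|V|^2$. Hence
\[
x_V=\partial_VG'-2G'_kV=0 .
\]

Near the preimage with label $i\in\{0,1\}$, equations \eqref{eq:qtilde} and \eqref{eq:Gprime} show that $G'-\delta\rho_1-\varphi(|V|^2)-f(t,V)$ depends on $\rho_0,\rho_1,\rho_k,t,V$ only through
\[
\rho_0+\rho_1+t^2+\varphi(|V|^2)\qquad\text{and}\qquad\rho_k+|V|^2-\varphi(|V|^2).
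\]
Since $G'_i=G'_0+i\delta$, at this preimage we have exactly
\begin{align}
x_t&=\partial_tf-2i\delta\,t,\label{eq:xt}\\
0=x_V&=2\bigl(\varphi'+(1-\varphi')(G'_k-G'_0)-i\delta\bigr)V+\partial_Vf .\label{eq:xV}
\end{align}
The bracket in \eqref{eq:xV} is bounded below by a positive constant independent of $\delta$. Hence $|V|=O(\sqrt\delta)$, and so $\varphi'=1$. The $w$-component of \eqref{eq:xV} becomes
\[
2(1-i\delta)w=2\delta-\theta'(w)\,b(t,v).
\]

For $i=0$ this gives $w<\delta+\frac18\delta^2$. So $\theta(w)=0$, and \eqref{eq:xt} gives $x_t=0$.

For $i=1$ it gives $w>(\delta-\frac18\delta^2)(1+\delta)>\delta+\frac23\delta^2$. So $\theta(w)=1$. Equation \eqref{eq:xt}, with $x_t=0$, and the $v$-component of \eqref{eq:xV} now read
\[
\partial_tb-2\delta t=0,\qquad\partial_vb+2(1-\delta)v=0 .
\]
This contradicts Lemma~\ref{lem:saddle}. Thus $G'$ is simple for small $\delta$.
\end{proof}

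Theorem~\ref{th:simple} follows by induction from the model $G=\rho_2$, with $d=0$ and $r=2$.

\section{Models in general position}\label{s:regular}

Simplicity limits the number of labels which are resonant for a given $\xi$. We also need each label to contribute only one sphere of solutions, and the remaining solutions to be under control.

\subsection{Embedded sheets}

Fix $j$. Write $v=(u,(y_l)_{l\ne j})$, and let $\xi'=(x,(z_l)_{l\ne j})$ be the corresponding part of $\xi$. On the closed unit ball define
\[
\Phi_j(v)=G(u,\rho),\qquad\text{where }\rho_l=|y_l|^2\ (l\ne j),\quad\rho_j=1-|v|^2 .
\]
With $s=G_j-\mu$, the system \eqref{eq:model} is equivalent to
\begin{equation}\label{eq:split}
\nabla\Phi_j(v)+2sv=\xi',\qquad2sy_j=z_j,\qquad|y_j|^2=1-|v|^2 .
\end{equation}
We say that the model is \textit{embedded} if, when all $m_l=1$, each map $\nabla\Phi_j$ is injective and has invertible derivative on the closed ball. This is an open condition on $G$ in the $C^2$ topology. It implies the same two properties for all $m_l$. Indeed, the equation $2(G_l-G_j)y_l=z_l$ places $y_l$ on a line through $0$ containing $z_l$, and in the directions orthogonal to that line the Hessian is $2(G_l-G_j)\ne0$.

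\begin{lemma}\label{lem:embed}
For every $r\ge2$ there is a simple embedded model of rank $r$ with $d\ge r$.
\end{lemma}

\begin{proof}
Start with a simple model $G$. For each $j$ let $I_j$ index the $d+r-1$ coordinates of $q$ other than $\rho_j$. For $a\in I_j$ put $\sigma_{ja}=1$ if $q_a$ is a coordinate of $u$, and $\sigma_{ja}=\operatorname{sign}(l-j)$ if $q_a=\rho_l$. Introduce new variables $w_j=(w_{ja})_{a\in I_j}$. Now let $q=(u,(\rho_l+|w_l|^2)_l)$, and define
\[
G'=G(q)+\sum_j\sum_{a\in I_j}\bigl(\eps\,q_aw_{ja}-\eps^3\sigma_{ja}w_{ja}^2\bigr).
\]
For small $\eps>0$ this is a simple model, being close to \eqref{eq:enlarge}. It has at least $r$ variables in place of $u$.

Fix $j$ and drop it from $w_j$ and $\sigma_{ja}$. Put $Y_l=(w_l,y_l)$ and $U=(u,(Y_l)_{l\ne j})$. The coordinates $q_a$, $a\in I_j$, are the components of $u$ and the $|Y_l|^2$. Let $\Gamma$ be $G$ expressed on $\Delta$ in terms of these coordinates. Then
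\[
\Phi'_j(U,w)=\Gamma(q)+\sum_a\bigl(\eps\,q_aw_a-\eps^3\sigma_aw_a^2\bigr)+H(U),\qquad\|H\|_{C^2}=O(\eps).
\]
Write $\Gamma_a=\partial\Gamma/\partial q_a$ and $c_a=\Gamma_a+\eps w_a$. For a block $l$ we have $\Gamma_l=G_l-G_j$, so $\sigma_lc_l\ge\kappa$ for a constant $\kappa>0$ independent of $\eps$.

Take two points of the ball with the same gradient. For any quantity $F$ write $[F]$ for the difference of its values at these points and $\overline F$ for their mean. The $w_a$-component of the gradient gives
\[
\eps\sigma_a[w_a]=[q_a]/(2\eps).
\]
Apart from $\nabla H$, the $u_a$-component is $c_a$ and the $Y_l$-component is $2c_lY_l$. Pair the differences of these components with $[u_a]$ and $\sigma_l[Y_l]$ respectively, and use the identity
\[
\la[2c_lY_l],[Y_l]\ra=2\overline{c_l}\,|[Y_l]|^2+[c_l]\,[|Y_l|^2].
\]
We obtain, with $C$ independent of $\eps$,
\begin{align*}
0&\ge2\sum_l\sigma_l\overline{c_l}\,|[Y_l]|^2+\sum_a\sigma_a[c_a][q_a]-C\eps|[U]|^2\\
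&\ge2\kappa\sum_l|[Y_l]|^2+\Bigl(\frac1{2\eps}-C\Bigr)\sum_a[q_a]^2-C\eps|[U]|^2 .
\end{align*}
Since $|[U]|^2\le\sum_l|[Y_l]|^2+\sum_a[q_a]^2$, for small $\eps$ this forces $[U]=0$, and then $[w]=0$. The same calculation, with derivatives along a vector in place of differences, shows that the Hessian of $\Phi'_j$ has no kernel.
\end{proof}

\subsection{Finite multiplicity}

\begin{lemma}\label{lem:finite}
Every model can be $C^2$-approximated on $\Delta$ by models which are analytic near $\Delta$ and have the following property. There is a number $M$ such that, for every $\xi$, the real solutions of the reduced system have total multiplicity at most $M$.
\end{lemma}

\begin{proof}
Approximate $G$ by a function
\[
G^\circ(q)+\sum_{a=1}^{d+r}\lambda_a\log(2-q_a),
\]
where $G^\circ$ is a polynomial and the $\lambda_a$ are small and linearly independent over $\mathbb Q$. The reduced system is then rational. If a real solution had infinite multiplicity, it would lie on an irreducible complex algebraic curve of solutions, along which no $2-q_a$ vanishes identically. On this curve
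\[
d\bigl(g-\la\xi,p\ra\bigr)=2\mu\la p,dp\ra=0 .
\]
So $\sum\lambda_a\,d\log(2-q_a)$ is the differential of a rational function. Taking residues on the smooth projective model of the curve gives $\sum\lambda_a\operatorname{ord}(2-q_a)=0$ at every point. Hence no $2-q_a$ has a zero or a pole, and all the $q_a$ are constant. Then $p$ is constant, and so is $\mu$ because $p\ne0$. This is a contradiction.

Thus for each $\xi$ there are finitely many real solutions, all of finite multiplicity. By compactness of the sphere and conservation of multiplicity, their total multiplicity is locally bounded in $\xi$. It equals $2$ for large $|\xi|$.
\end{proof}

We call a model \textit{regular, with bound $M$}, if it is simple, embedded, and as in Lemma~\ref{lem:finite}. By the two lemmas, regular models with $d\ge r$ exist for all $r\ge2$. Regular models also exist for $r=0$ and any $d\ge1$, the conditions on sheets being empty.

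\begin{prop}\label{prop:structure}
Let $G$ be regular with bound $M$, and let $m_1,\dots,m_r$ and $\xi$ be arbitrary. The solutions of \eqref{eq:model} consist of finitely many non-resonant points and at most two resonant spheres, possibly of radius zero.

Near a $j$-resonant sphere the first equation of \eqref{eq:split} has a unique solution $v(s)$, and $P_*(s)=1-|v(s)|^2$ vanishes at $s=0$ to a finite order $\ell\ge0$. Give this sphere the weight $\ell+2$, and give each non-resonant point its multiplicity as weight. Then the total weight is at most $M$.
\end{prop}

\begin{proof}
At most two labels are resonant because $G$ is simple. Each gives one sphere, and $v(s)$ exists, because $G$ is embedded.

Rotate each block so that $z_l$ lies on its first axis, and compare with the reduced system. At a non-resonant solution, the equation for any other coordinate of $y_l$ is that coordinate times a unit. So such solutions, and their multiplicities, are those of the reduced system.

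The function $P_*$ is also the same for both systems, and near $s=0$, $v=v(0)$ the reduced one is equivalent to
\[
sy=0,\qquad y^2=P_*(s).
\]
If $P_*(0)>0$ this has two simple solutions with $s=0$. If $P_*(0)=0$ it has one. That solution has finite multiplicity, so $\ell$ is finite, and its local algebra has basis $1,s,\dots,s^\ell,y$. In both cases the total multiplicity is $\ell+2$.
\end{proof}

\section{Breaking the symmetry}\label{s:count}

The constant $M$ does not depend on the $m_j$. It remains to break each resonant sphere into few points, using a function already constructed in dimension $m_j$. The normals problem reappears on that sphere in a slightly distorted form, so the induction must carry a little more than a bound for \eqref{eq:normal}.

\begin{defs}\label{def:stable}
A smooth function $g$ on $S^{n-1}$ has \textit{stable count at most $N$} if there is a neighbourhood of the constant function $1$ in $C^\infty(\RR^2)$ such that, for all $T$ in this neighbourhood and all $\xi\in\RR^n$, the equation
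\begin{equation}\label{eq:stable}
\nabla^Sg(p)=T\Bigl(g(p),\frac{\la\xi,p\ra}{1+|\xi|}\Bigr)\,\xi^\top
\end{equation}
has at most $N$ solutions.
\end{defs}

The topology is that of uniform convergence of each derivative on compact sets. Only the values of $T$ on a fixed compact set matter. Taking $T=1$ gives \eqref{eq:normal}.

Below we work with sequences, suppress their index, and pass to subsequences freely. We use the implicit function theorem in this form: if a system with parameters converges in $C^\infty$ to one with a nondegenerate solution, then it has a unique nearby solution, and this converges in $C^\infty$ as a function of the parameters.

\subsection{Normals near a sphere of contact}

For a smooth function $\gamma$ on $S^{m-1}$ put
\begin{equation}\label{eq:psi}
\psi(y)=e^{-1/|y|}\,\gamma(y/|y|),\qquad\psi(0)=0 .
\end{equation}
This is smooth on $\RR^m$, and each of its derivatives is $O(|y|^k)$ at $0$ for every $k$. The flatness allows us to treat the collapsed spheres together with the others.

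\begin{lemma}\label{lem:sphere}
Let $\gamma$ have stable count at most $N$. Consider a sequence of systems in $(s,y)\in\RR\times\RR^m$,
\begin{equation}\label{eq:ear}
2sy+\delta\nabla\psi(y)=\tau(s,A,B)\,z,\qquad|y|^2=P(s,A,B),
\end{equation}
where $A=\delta\psi(y)$ and $B=\la z,y\ra$. Assume that $0<\delta\to0$ and $z\to0$. Assume that $\tau\to1$ and $P\to P_*$ in $C^\infty$ near the origin of $\RR^3$, where $P_*$ depends only on $s$ and vanishes at $s=0$ to finite order $\ell\ge0$. If each system has $L$ distinct solutions with $|y|\le1$, and on all of them $s\to0$, then
\[
L\le N+2(\ell+2).
\]
\end{lemma}

\begin{proof}
Put $R=|y|$. We may assume that each of the $L$ sequences of solutions is of one of the three types below.

\smallskip\noindent
\textit{Type 1: $y=0$.} Then $z=0$ and $P(s,0,0)=0$. By Rolle's theorem there are at most $\ell$ such solutions.

\smallskip\noindent
\textit{Type 2: $R>0$ and $|s|\ge cR^3$ for a constant $c>0$.}
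Then $R\to0$ and $\delta\nabla\psi(y)=o(|s|R)$, so $\zeta=|z|$ is asymptotic to $2|s|R$. In particular $z\ne0$, so Types 1 and 2 do not both occur. Also $R^4=O(\zeta)$ and $\zeta^3=O(s^4)$. Hence eventually
\[
R<\zeta^{1/5},\qquad|s|>\zeta^{4/5}.
\]

Fix a small $s_0>0$. For $s$ in either of the intervals $\zeta^{4/5}\le\pm s\le s_0$, the map
\[
y\mapsto\bigl(\tau z-\delta\nabla\psi(y)\bigr)/2s
\]
is a contraction of the ball $|y|\le\zeta^{1/5}$. So the first equation of \eqref{eq:ear} has a unique solution $y(s)$ in this ball. Implicit differentiation shows that each derivative of $y(s)$ is bounded by a fixed power of $1/\zeta$. Since $\psi$ is flat at $0$, the functions
\[
A(s)=\delta\psi(y(s)),\qquad D(s)=\delta\nabla\psi(y(s)),\qquad A_1(s)=\la D(s),y(s)\ra
\]
tend to zero with all their derivatives, uniformly on the two intervals.

Pairing the first equation of \eqref{eq:ear} with $y$ shows that every solution satisfies
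\[
\tau(s,A,B)\,B=2sP(s,A,B)+A_1 .
\]
This determines $B$ as a function of $(s,A,A_1)$, converging in $C^\infty$ to $2sP_*(s)+A_1$. Substitute this function, and then $A(s)$ and $A_1(s)$, into $\tau$ and $P$. Since $2sy=\tau z-D$, each solution of Type 2 is a zero of
\[
F(s)=4s^2P-|\tau z-D(s)|^2 .
\]
Now $F-4s^2P_*$ tends to zero with all its derivatives, uniformly on the two intervals. The derivative of order $\ell+2$ of $4s^2P_*$ does not vanish for $|s|\le s_0$. So $F$ has at most $\ell+2$ zeros in each interval. As $s$ determines $y$, there are at most $2(\ell+2)$ solutions of Type 2.

\smallskip\noindent
\textit{Type 3: $R>0$ and $s=o(R^3)$.}
Then \eqref{eq:ear} gives $z=o(R^4)$, and $A$, $B$ are $o(R^5)$. Hence $R^2=P(0,0,0)+o(R^3)$. So $R_0=\sqrt{P(0,0,0)}$ is positive, and all solutions of this type can be written as
\[
y=R\omega,\qquad R=R_0(1+R_0\hat r),\qquad s=R_0^3\hat s,
\]
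with $\omega\in S^{m-1}$ and $\hat r,\hat s\to0$. We may assume that $R_0$ converges. Put
\[
\lambda=\delta e^{-1/R_0},\qquad\hat\xi=R_0z/\lambda,\qquad\alpha=\gamma(\omega),\qquad\beta=\frac{\la\hat\xi,\omega\ra}{1+|\hat\xi|},
\]
and $W=\exp\bigl(\hat r/(1+R_0\hat r)\bigr)$. Then $\delta e^{-1/R}=\lambda W$, and
\[
A=\lambda W\alpha,\qquad B=(\lambda+R_0|z|)(1+R_0\hat r)\,\beta .
\]
Regard these as functions of the independent variables $(\hat r,\hat s,\alpha,\beta)$, with $\hat r,\hat s$ small and $\alpha,\beta$ bounded. Together with all their derivatives, $A=o(R_0^6)$ and $B=o(R_0^5)$.

Since $\la\nabla\psi(y),y\ra=\psi(y)/R$, the radial component of the first equation of \eqref{eq:ear}, and the second equation, become
\[
\hat s=\frac{\tau B-A/R}{2R_0^3R^2},\qquad
2\hat r+R_0\hat r^2=\frac{P(R_0^3\hat s,A,B)-P(0,0,0)}{R_0^3}.
\]
The first right-hand side tends to $0$ in $C^\infty$. The second tends in $C^\infty$ to a function of $\hat s$ alone which vanishes at $\hat s=0$. The limiting system therefore has the nondegenerate solution $\hat r=\hat s=0$. So $\hat r$ and $\hat s$ are smooth functions of $(\alpha,\beta)$, tending to $0$ in $C^\infty$.

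What remains of \eqref{eq:ear} is the component tangent to $S^{m-1}$, namely
\[
\nabla^S\gamma(\omega)=T(\alpha,\beta)\,\hat\xi^\top,\qquad T=\tau\,(1+R_0\hat r)/W .
\]
Here $T\to1$ in $C^\infty$. By Definition~\ref{def:stable} there are at most $N$ possible points $\omega$, and $\omega$ determines the solution.

\smallskip
Adding the three contributions proves the lemma.
\end{proof}

\subsection{The induction on dimension}

\begin{prop}\label{prop:step}
Let $G$ be a regular model with bound $M$, and let $g$ be its function on $S^{n-1}$, where $n=d+\sum m_j$. For each $j$ let $\gamma_j$ be a function on $S^{m_j-1}$ with stable count at most $N$, and define $\psi_j$ by \eqref{eq:psi}. Then, for all small $\delta>0$,
\[
g_\delta(p)=g(p)+\delta\sum_j\psi_j(y_j)
\]
has stable count at most $2N+2M$.
\end{prop}

\begin{proof}
Otherwise there are sequences $\delta\to0$, $T\to1$ and $\xi$ for which equation \eqref{eq:stable} for $g_\delta$ has $2N+2M+1$ distinct solutions. If $|\xi|\to\infty$ there are eventually only two, as in \S\ref{ss:support}. So we may assume $\xi\to\xi_*$. Write the equation as
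\[
\nabla g_\delta(p)-2\mu p=\tau\,\xi,\qquad|p|^2=1,\qquad\tau=T\Bigl(g_\delta(p),\frac{\la\xi,p\ra}{1+|\xi|}\Bigr).
\]
This system converges in $C^\infty$ to \eqref{eq:model} with parameter $\xi_*$. We may assume that each chosen solution $(p,\mu)$ converges to one of the solutions described in Proposition~\ref{prop:structure}. By Lemma~\ref{lem:mult}, the number converging to a given non-resonant point is at most its weight.

Consider those converging to points of the $j$-resonant sphere. For them $s=G_j-\mu\to0$, and also $z_j\to0$. Put $A=\delta\psi_j(y_j)$ and $B=\la z_j,y_j\ra$. As in \eqref{eq:split}, the equations for the variables $v$ are
\[
\nabla\Phi_j(v)+2sv+\delta\nabla_v\sum_{l\ne j}\psi_l(y_l)=\tau\,\xi' .
\]
Here $\tau$ is a function of $(v,A,B)$, because
\[
g_\delta(p)=\Phi_j(v)+\delta\sum_{l\ne j}\psi_l(y_l)+A,\qquad\la\xi,p\ra=\la\xi',v\ra+B .
\]
The Hessian of $\Phi_j$ is invertible. So these equations determine $v$ as a function of $(s,A,B)$, converging in $C^\infty$ to the function $v(s)$ of Proposition~\ref{prop:structure}. The equations left for $(s,y_j)$ are exactly \eqref{eq:ear}, with $P=1-|v|^2\to P_*$. By Lemma~\ref{lem:sphere} their number of solutions in question is at most $N$ plus twice the weight of the sphere.

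There are at most two resonant spheres and the total weight is at most $M$. So there are at most $2N+2M$ solutions in all, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\mathcal N(n)$ be the least stable count of a smooth function on $S^{n-1}$. It is finite, by Proposition~\ref{prop:step} with $r=0$ and $d=n$.

Choose $r\ge3$ such that $\kappa=\log2/\log r\le\eps$. Take a regular model of rank $r$, with $d\ge r$ and bound $M$. For $n\ge d+r$ write $n-d=\sum m_j$ with the $m_j$ as equal as possible, so that $1\le m_j\le n/r$. Proposition~\ref{prop:step} gives
\[
\mathcal N(n)+2M\le2\max_j\bigl(\mathcal N(m_j)+2M\bigr).
\]
Choose $C$ such that $\mathcal N(n)+2M\le Cn^\kappa$ for $n<d+r$. Since $2(n/r)^\kappa=n^\kappa$, this inequality holds for all $n$ by induction. The required bodies are those with support function $1+cg$, where $g$ has stable count $\mathcal N(n)$ and $c>0$ is small.
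\end{proof}

\subsection{An open set of examples}

\begin{proof}[Proof of Theorem~\ref{th:open}]
Take a regular model of rank $r>4/\eps$ with $d\ge r$, and choose $m_j\le n/r$ as above. This time use the analytic perturbation
\[
g_\delta=g+\delta\sum_j\sum_{i=1}^{m_j}i\,y_{ji}^2 .
\]
We claim that, for small $\delta>0$ and all $\xi$, the real solutions of \eqref{eq:lagrange} for $g_\delta$ have total multiplicity at most $M+4n/r$.

Argue with sequences $\delta\to0$ and $\xi\to\xi_*$ as before. The solutions near a non-resonant point have total multiplicity at most its weight. Near a $j$-resonant sphere, eliminate $v$ and drop the index $j$. The system becomes
\[
2(s+\delta i)y_i=z_i\quad(1\le i\le m),\qquad\sum_iy_i^2=P(s),
\]
where $z\to0$, and $P\to P_*$ holomorphically on a small disc. At each complex solution $s$ is a root of the holomorphic function
\[
Q(s)=\Bigl(4P(s)-\sum_i\frac{z_i^2}{(s+\delta i)^2}\Bigr)\prod_i(s+\delta i)^2 .
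\]
Since $Q\to4s^{2m}P_*(s)$, it has $2m+\ell$ roots near $0$. Each root gives at most two vectors $y$, so the solutions are isolated. Perturb the $z_i$ slightly to make them nonzero, keeping $P$ fixed; this conserves multiplicities. The $y_i$ can then be eliminated, and the multiplicities are those of the roots of $Q$. So the sphere contributes at most $2m+\ell$. As there are at most two such spheres, the claim follows.

Fix such a $\delta$. By Lemma~\ref{lem:mult} and compactness, for every function sufficiently $C^\infty$-close to $g_\delta$ and every $\xi$, equation \eqref{eq:normal} has at most $M+4n/r$ solutions. This is less than $\eps n$ for large $n$.
\end{proof}

\section{Further investigations}\label{s:further}

Let $N(n)$ be the largest integer such that every smooth body in $\RR^n$ has a point of $\RR^n$ lying on at least $N(n)$ normals. Theorem~\ref{th:main} says that $\log N(n)/\log n\to0$, while Heil's theorem gives $N(n)\ge6$ for $n\ge3$. We do not know whether $N(n)$ is bounded. By Remark~\ref{rem:two}, the factor $2$ in Proposition~\ref{prop:step} cannot be removed by making the sheets disjoint.

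The constants $d$ and $M$ come from compactness arguments, and we have not estimated them. Consequently we have no explicit rate in Theorem~\ref{th:main} and no explicit dimension in which the conjecture fails; the case $n=5$ is not decided here. We also do not know whether the bound $C_\eps n^\eps$ can be attained by a real-analytic body, or on an open set of smooth bodies.

\begin{thebibliography}{99}
\bibitem{AU} N.Ando and M.Umehara, `A simple construction of smooth counterexamples to the Loewner and Carath\'eodory conjectures', arXiv:2610.34036 (2026).
\bibitem{AGV} V.I.Arnold, S.M.Gusein-Zade and A.N.Varchenko, {\em Singularities of Differentiable Maps}, Vol.~I, Birkh\"auser 1985.
\bibitem{CFG} H.T.Croft, K.J.Falconer and R.K.Guy, {\em Unsolved Problems in Geometry}, Springer 1991.
\bibitem{EM} Y.Eliashberg and N.Mishachev, {\em Introduction to the $h$-Principle}, Amer.\ Math.\ Soc.\ 2002.
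\bibitem{GRU} P.Giblin, G.Reeve and R.Uribe-Vargas, `Contact with circles and Euclidean invariants of smooth surfaces in $\RR^3$', arXiv:2108.13282 (2021).
\bibitem{GP} A.Grebennikov and G.Panina, `A note on the concurrent normal conjecture', {\em Acta Math.\ Hungar.} 167 (2022), 529--532.
\bibitem{Heil79} E.Heil, `Existenz eines 6-Normalenpunktes in einem konvexen K\"orper', {\em Arch.\ Math.} 32 (1979), 412--416.
\bibitem{Heil85} E.Heil, `Concurrent normals and critical points under weak smoothness assumptions', {\em Ann.\ New York Acad.\ Sci.} 440 (1985), 170--178.
\bibitem{MM} Y.Martinez-Maure, `On the concurrent normals conjecture for convex bodies', {\em Mathematika} 68 (2022), 620--650.
\bibitem{MiMi} C.A.Micchelli and P.Milman, `A formula for Kergin interpolation in $\RR^k$', {\em J. Approx.\ Theory} 29 (1980), 294--296.
\bibitem{Montaldi} J.A.Montaldi, `Surfaces in 3-space and their contact with circles', {\em J. Diff.\ Geom.} 23 (1986), 109--126.
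\bibitem{NPS} I.Nasonov, G.Panina and D.Siersma, `Concurrent normals problem for convex polytopes and Euclidean distance degree', {\em Acta Math.\ Hungar.} 174 (2024), 522--538.
\bibitem{PS} G.Panina and D.Siersma, `Counting normals to closed curves in $\RR^3$', arXiv:2602.06645 (2026).
\bibitem{Pardon} J.Pardon, `Concurrent normals to convex bodies and spaces of Morse functions', {\em Math.\ Ann.} 352 (2012), 55--71.
\bibitem{Porteous} I.R.Porteous, {\em Geometric Differentiation}, Cambridge University Press, second edition 2001.
\bibitem{Siersma} D.Siersma, `Critical point theory for the distance function on PL-spaces', arXiv:2610.13297 (2026).
\end{thebibliography}

\end{document}
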